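\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

\title[Non-dense orbits and exponential mixing]{On non-dense orbits of exponentially mixing dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-dense orbits; Hausdorff dimension; Exponential mixing; Large deviations; Dimension drop}

\begin{document}

\begin{abstract}
Let $f$ be a $C^{1+\theta}$-diffeomorphism or covering map of a closed manifold which is exponentially mixing with respect to a volume. No hyperbolicity is assumed. We show that the points whose forward orbit stays away from a given point form a set of full Hausdorff dimension. In particular $f$ is neither minimal nor uniquely ergodic. We also prove that exponential mixing implies exponential large deviation bounds for all continuous observables. As a consequence, the points whose orbit misses a given open set form a set of less than full dimension.
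\end{abstract}

\maketitle

\section{Introduction}
Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, and $f:M\to M$ is a $C^{1+\theta}$ local diffeomorphism, $0<\theta\le1$. We assume that $f$ preserves a probability measure $\mu$ whose density with respect to the volume is bounded above and away from zero. As in \cite{Wu}, $ND(f)$ denotes the set of points with non-dense forward orbit, and for $Z\subset M$ we put
\[
E(f,Z):=\{x\in M: Z\cap\overline{\{f^k(x):k\ge0\}}=\emptyset\}.
\]
When $\mu$ is ergodic, $ND(f)$ is a null set. Two finer questions have guided the study of this set. Does $E(f,\{y\})$ have full Hausdorff dimension? And does the dimension drop once the neighborhood of $y$ to be avoided is fixed?

Full dimension was proved by Urba\'nski \cite{U} for expanding maps and for transitive Anosov diffeomorphisms and flows (see also \cite{Dol1}), by Kleinbock and Margulis \cite{KM} for homogeneous flows, and by Wu \cite{Wu2} for partially hyperbolic diffeomorphisms. Campos and Gelfert \cite{CG} treated nonuniformly hyperbolic surface diffeomorphisms. For algebraic or conformal systems the set is often winning for Schmidt games: see \cite{BFK,T,Wu}, and \cite{Du,J} for recent results without uniform expansion. The dimension drop has been studied mostly on homogeneous spaces, where Kleinbock and Mirzadeh \cite{KMi1,KMi2} derive it from exponential mixing and the algebraic structure.

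Each of these results starts from a geometric structure which is given in advance, such as a group action, a uniformly expanded foliation or a horseshoe. Positive entropy cannot replace this structure: Herman \cite{H} constructed a minimal analytic diffeomorphism with positive topological entropy, for which $ND(f)$ is empty. (See \cite{LT} for recent results on the flexibility of entropy in smooth dynamics.)

In this paper we answer both questions under a purely statistical hypothesis. We say that $f$ is \emph{exponentially mixing} if there are $C,\eta>0$ such that
\begin{equation}\label{e:mix}
\Big|\int \psi\cdot\varphi\circ f^n\,d\mu-\int\psi\,d\mu\int\varphi\,d\mu\Big|\le Ce^{-\eta n}\|\psi\|_{\rm Lip}\|\varphi\|_{\rm Lip}
\end{equation}
for all Lipschitz functions $\psi,\varphi$ and all $n\ge0$. By smoothing, any H\"older or $C^\ell$ norm gives the same notion. Such a map may have any number of zero Lyapunov exponents, and no continuous invariant splitting is assumed. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that an exponentially mixing diffeomorphism is Bernoulli. That theorem describes almost every orbit. Ours describe the exceptional ones.

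\subsection{Full Hausdorff dimension}
\begin{theorem}\label{main1}
Let $f$ be exponentially mixing, let $Z\subset M$ have upper box dimension less than $d$, and let $U\subset M$ be open and nonempty. There is $C>0$ such that for all small $c>0$,
\[
\dim_H\{x\in U:\dist(f^k(x),Z)\ge c\text{ for all }k\ge0\}\ \ge\ d-\frac{C}{|\log c|}.
\]
In particular $\dim_H(E(f,Z)\cap U)=\dim_H(ND(f)\cap U)=d$.
\end{theorem}

The closure of a non-dense orbit carries an invariant measure other than $\mu$. So the phenomenon found by Herman cannot occur in our setting:

\begin{corollary}
An exponentially mixing map is neither minimal nor uniquely ergodic.
\end{corollary}

Taking an orbit segment for $Z$, one obtains the corresponding statement for flows whose time-one map is exponentially mixing.

\subsection{Large deviations and dimension drop}
Write $S_n\varphi=\sum_{k<n}\varphi\circ f^k$. Our main result is the following.

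\begin{theorem}\label{main2}
Let $f$ be exponentially mixing. For every continuous $\varphi:M\to\mathbb R$ and every $\epsilon>0$ there are $C,c>0$ such that
\[
\mu\Big\{x:\Big|\frac1nS_n\varphi(x)-\int\varphi\,d\mu\Big|\ge\epsilon\Big\}\le Ce^{-cn}\qquad\text{for all }n\ge1.
\]
\end{theorem}

Bounds of this kind are known for uniformly hyperbolic systems \cite{Y}, for systems modeled by Young towers with exponential tails \cite{MN,RY}, and for partially hyperbolic systems with a unique $u$-Gibbs state \cite{Dol2}. Alves, Freitas, Luzzatto and Vaienti \cite{AFLV} derive large deviations from decay of correlations alone. They obtain stretched exponential bounds from decay against all bounded functions, and exponential bounds from decay against all integrable functions. Neither hypothesis can hold for a diffeomorphism. As far as we know, the implication in Theorem \ref{main2} is new.

\begin{theorem}\label{main3}
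Let $f$ be exponentially mixing.
\begin{enumerate}
\item For every nonempty open $O\subset M$, the set of points whose forward orbit misses $O$ has upper box dimension less than $d$.
\item For every continuous $\varphi$ and every $\epsilon>0$, the set of points $x$ with $\limsup_n|\frac1nS_n\varphi(x)-\int\varphi\,d\mu|\ge\epsilon$ has Hausdorff dimension less than $d$.
\end{enumerate}
\end{theorem}

The proofs follow small discs along orbits. We apply mixing to a disc after thickening it. This idea goes back to Margulis and is used in \cite{KM}; its use at exponentially small scales in the presence of zero exponents is due to \cite{DKRH}. Our control of the size and curvature of discs is in the spirit of the effective hyperbolicity of Climenhaga and Pesin \cite{CP}.

The difficulty in Theorem \ref{main2} is that Pesin theory says nothing about a set of subexponentially small measure. Along its orbits, expansion may be gained and then lost again on many different time scales. We measure this loss by one quantity, the \emph{deficiency} of a tangent plane, and we add to $S_n\varphi$ a small multiple of the maximal volume growth. At the critical level where large deviations for this sum would begin to fail, a suitable decomposition of the orbit into blocks of varying length has small total deficiency. Mixing can then be applied at all scales at once.

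The paper is organized as follows. Section 2 contains the estimates on discs. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections 3, 4 and 5. From now on $f$ satisfies \eqref{e:mix}, so $\mu$ is ergodic.

\section{Discs and their images}

\subsection{Deficiency of a plane}
We regard $M$ as a submanifold of some $\mathbb R^D$, with the induced metric, and we measure distances in $\mathbb R^D$. This affects none of the statements. For $Y\subset M$ let $Y^s$ be the closed $s$-neighborhood of $Y$ in $M$. Let $\pi:\Omega\to M$ be the nearest point projection of a closed tubular neighborhood. We extend $f$ to $\Omega$ as $f\circ\pi$, keeping the name $f$.

A \emph{plane} is a linear subspace of $\mathbb R^D$, possibly $\{0\}$. For planes of equal dimension we use the metric
\[
|P-P'|=\sup\{\dist(w,P'):w\in P,\ |w|\le1\}.
\]

Put $\alpha=\eta/(2d+4)$. Fix a number $\gamma$ which is not a Lyapunov exponent of $\mu$, with
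\[
0<\gamma\le\min\{1,\theta\alpha/20\}.
\]
For $x\in\Omega$, a plane $P$ and $m\ge1$, define
\begin{gather*}
J_m(x,P)=\log\Jac(D_xf^m|_P)-\gamma m\dim P,\\
\Phi_m(x)=\max_PJ_m(x,P),\qquad \delta_m(x,P)=\Phi_m(x)-J_m(x,P)\ge0 .
\end{gather*}
The maximum is over planes of all dimensions. We call $\delta_m(x,P)$ the \emph{deficiency}. If $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of $D_xf^m$, then
\begin{equation}\label{e:Phi}
\Phi_m(x)=\sum_i\max\{\log\sigma_i-\gamma m,0\}.
\end{equation}
The function $J$ is additive along orbits, so $\Phi$ is subadditive on $M$.

Fix $L\ge1$ such that the following hold for all $m\ge1$. On $\Omega$, the Lipschitz constant of $f^m$ and the $\theta$-H\"older constant of $Df^m$ are at most $e^{Lm}$. For $x\in M$, the singular values of $D_xf^m|_{T_xM}$ are at least $e^{-Lm}$, and $\Phi_m(x)\le Lm$, and $\delta_m(x,P)\le Lm$ for all $P\subset T_xM$. The letter $C$ denotes constants which depend only on the data fixed so far and may change from line to line.

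\begin{lemma}\label{linear}
Let $A=D_xf^m$ and $A'=D_{x'}f^m$. Let $P,P'$ be planes of equal dimension, and put $\delta=\delta_m(x,P)$ and $\delta'=\delta_m(x',P')$. Suppose that $\delta<\infty$.
\begin{enumerate}
\item For $w\in P$ one has $|Aw|\ge e^{\gamma m-\delta}|w|$. For $w\in\mathbb R^D$ one has $\dist(Aw,AP)\le e^{\gamma m+\delta}\dist(w,P)$.
\item If $\delta'<\infty$, then $|A'P'-AP|\le e^{\delta+\delta'}|P-P'|+e^{Lm+\delta'}|x-x'|^\theta$.
\item There is a constant $C_0$ with the following property. If $|x-x'|\le e^{-C_0m}$, then $|\Phi_m(x)-\Phi_m(x')|\le\frac14$. If in addition $|P-P'|\le e^{-C_0m}$ and $\delta\le3Lm$, then $|J_m(x,P)-J_m(x',P')|\le\frac14$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a unit vector $w\in P$,
\[
J_m(x,P)\le\log|Aw|-\gamma m+J_m(x,P\cap w^\perp).
\]
For a unit vector $w\perp P$,
\[
J_m(x,P+\mathbb Rw)=J_m(x,P)+\log\dist(Aw,AP)-\gamma m.
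\]
Now use that $J_m(x,\cdot)\le\Phi_m(x)$.

(2) Let $w\in P'$ with $|A'w|=1$. By (1), $|w|\le e^{\delta'-\gamma m}$ and
\[
\dist(A'w,AP)\le\|A'-A\|\,|w|+e^{\gamma m+\delta}|P-P'|\,|w|.
\]

(3) Singular values are $1$-Lipschitz functions of the matrix, so the first claim follows from \eqref{e:Phi}. For the second, $\Jac(A|_P)\ge e^{-3Lm}$, and this Jacobian is a Lipschitz function of $(A,P)$ with constant $Ce^{DLm}$.
\end{proof}

We put $C_1=2(C_0+6L)/\theta$. We also fix an integer $m_*$, large enough for the estimates of this section.

\subsection{Discs}
\begin{definition}
A \emph{disc of size $r$} centered at $o$ is a $C^1$ graph
\[
\Delta=\{o+v+g(v):v\in P,\ |v|\le r\}\subset\mathbb R^D,
\]
where $P$ is a plane and $g$ takes values in $P^\perp$, such that $g(0)=0$, $Dg(0)=0$, $\|Dg\|\le1$ and
\[
|T_y\Delta-T_z\Delta|\le r^{-\theta/2}|y-z|^\theta\qquad\text{for all }y,z\in\Delta.
\]
For $0<t\le1$ we write $t\Delta$ for the part of $\Delta$ over $\{|v|\le tr\}$.
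\end{definition}

It follows that $\|Dg\|\le3r^{\theta/2}$. We write $u$ for the dimension of a disc and $\vol$ for the $u$-dimensional volume. The case $u=0$ is allowed; then $\vol$ is the counting measure. All our discs will lie in $M$ or very close to it.

\begin{lemma}\label{step}
Let $m\ge m_*$ and $0\le\delta\le2Lm$, and let
\begin{equation}\label{e:radii}
r\le e^{-C_1m},\qquad 0<r'\le r\exp\Big(\frac{\gamma m}2-\frac{6\delta}\theta\Big).
\end{equation}
Let $\Delta$ be a disc of size $r$, and let $x\in\frac12\Delta$ satisfy $\delta_m(x,T_x\Delta)\le\delta+1$. Then:
\begin{enumerate}
\item on $\Delta$, the functions $J_m(y,T_y\Delta)$ and $\Phi_m(y)$ differ from their values at $x$ by at most $\frac14$;
\item $|f^my-f^mz|\ge e^{\gamma m-\delta-2}|y-z|\ge8(r'/r)|y-z|$ for $y,z\in\Delta$;
\item $f^m\Delta$ contains a disc $\Delta'$ of size $r'$ centered at $f^mx$, and for $t\le1$ every point of $f^m\Delta$ within distance $tr'$ of $f^mx$ lies in $t\Delta'$.
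\end{enumerate}
\end{lemma}
\begin{proof}
We have $r^{\theta/2}\le e^{-(C_0+6L)m}$, so (1) follows from Lemma \ref{linear}(3).

Let $A=D_xf^m$ and $P=T_x\Delta$. For $y,z\in\Delta$ let $w$ be the projection of $y-z$ to $P$. Then $|y-z-w|\le Cr^{\theta/2}|w|$ and $|Aw|\ge e^{\gamma m-\delta-1}|w|\ge e^{-3Lm}|w|$. Hence
\[
|f^my-f^mz-Aw|\le Ce^{Lm}r^{\theta/2}|w|\le e^{-m}|Aw|.
\]
This gives (2), even after projecting $f^my-f^mz$ to $AP$. It also shows that $f^m\Delta$ is a $C^1$ graph of slope at most $1$ over a subset of $f^mx+AP$. The boundary of $\Delta$ is at distance at least $r/2$ from $x$, so this subset contains the ball of radius $r'$ about $f^mx$.

Let $\Delta'$ be the graph over that ball. By (1), (2) and Lemma \ref{linear}(2), its tangent planes are $\theta$-H\"older with constant at most
\[
\big(e^{2\delta+4}r^{-\theta/2}+e^{4Lm}\big)e^{-\theta(\gamma m-\delta-2)}\le e^{7+3\delta-\theta\gamma m}r^{-\theta/2}\le(r')^{-\theta/2}.\qedhere
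\]
\end{proof}

\subsection{Coverings and mixing}
A \emph{scheme} with $k\ge1$ blocks consists of integers $m_j\ge m_*$ and numbers $0\le\delta_j\le2Lm_j$ for $0\le j<k$, and radii $r_0,\dots,r_k$, such that $(m_j,\delta_j,r_j,r_{j+1})$ satisfies \eqref{e:radii} for each $j<k$. We put $t_j=m_0+\dots+m_{j-1}$ and $n=t_k$.

For $x\in M$ and $P\subset T_xM$, the \emph{deficiency in block $j$} is $\delta_{m_j}(f^{t_j}x,Df^{t_j}P)$. The pair $(x,P)$ \emph{follows} the scheme if this is at most $\delta_j$ for every $j<k$. For a point of a disc we always take $P$ to be the tangent plane.

The next proposition is the only place where \eqref{e:mix} is used, apart from ergodicity.

\begin{proposition}\label{cover}
Fix a scheme. Let $\Delta\subset M$ be a disc of size $r_0$, and let $X\subset\frac12\Delta$ be a set of points which follow the scheme. There is a finite set $\mathcal N\subset X$, and for each $x\in\mathcal N$ a compact set $V_x\subset\Delta$ and a disc $\Delta_x\subset M$ of size $r_k$, with the following properties.
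\begin{enumerate}
\item $f^n$ maps $V_x$ diffeomorphically onto $\frac12\Delta_x$. Its Jacobian is constant up to a factor $C^k$, and it expands distances by at least $\prod_je^{\gamma m_j-\delta_j-2}$. For $y\in V_x$ and $j<k$, one has $|f^{t_j}y-f^{t_j}x|\le r_j/8$, and the deficiencies of $y$ and $x$ in block $j$ differ by at most $1$.
\item The sets $V_x$ cover $X$, and no point lies in more than $C^k$ of them. In particular $\sum_x\vol V_x\le C^kr_0^u$.
\item If $r_j\ge e^{-\gamma n}$ for all $0\le j\le k$, then
\[
\sum_{x\in\mathcal N}\vol V_x\le C^kr_0^u\Big(\mu\big((f^nX)^{r_k}\big)+e^{-\eta n/2}\Big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x\in X$ and $x_j=f^{t_j}x$. Starting from $\Delta_0=\Delta$, Lemma \ref{step} gives discs $\Delta_{j+1}\subset f^{m_j}\Delta_j$ of size $r_{j+1}$ centered at $x_{j+1}$. Let $\Delta_x=\Delta_k$, and let $V_x$ be the pullback of $\frac12\Delta_x$ along this chain of injective maps. Then (1) follows from Lemma \ref{step}(1),(2).

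Define
\[
d_*(y,z)=\max_{0\le j\le k}\frac{|f^{t_j}y-f^{t_j}z|}{r_j},
\]
and let $\mathcal N$ be a maximal subset of $X$ whose points are at $d_*$-distance more than $\frac12$ from each other. If $y\in X$ and $d_*(x,y)\le\frac12$, then Lemma \ref{step}(3) shows inductively that $f^{t_j}y\in\frac12\Delta_j$. So $y\in V_x$, and these sets cover $X$. Next, $V_x$ lies in the $d_*$-ball of radius $1$ about $x$. As $d_*$ is induced by a norm on $\mathbb R^{D(k+1)}$, such a ball contains at most $5^{D(k+1)}$ points of $\mathcal N$. This proves (2).

We turn to (3). The hypothesis and \eqref{e:radii} give
\begin{equation}\label{e:small}
\sum_j\delta_j\le\frac{\gamma n}4,\qquad Lm_j\le\frac{\gamma n}{12},\qquad k\le\frac n{m_*}\le\frac{\gamma n}{8}.
\end{equation}
Put $\rho=e^{-\alpha n}$. Let $v$ be a vector orthogonal to the tangent plane of $\Delta$ at its center, with $|v|\le\rho$. We compare $\Delta$ with its translate $\Delta+v$.

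Fix $x\in\mathcal N$ and let $P_j=Df^{t_j}T_x\Delta$. Put $\Delta'_0=\Delta+v$ and $y_0=x+v$. We construct discs $\Delta'_{j+1}\subset f^{m_j}\Delta'_j$ of size $r_{j+1}$ centered at $f^{m_j}y_j$, and points $y_{j+1}\in\frac12\Delta'_{j+1}$. The quantities $a_j=|y_j-x_j|$ and $b_j=|T_{y_j}\Delta'_j-P_j|$ will satisfy
\begin{equation}\label{e:rec}
a_{j+1}\le e^{\gamma m_j+\delta_j+2}a_j,\qquad b_{j+1}\le e^{2\delta_j+1}b_j+e^{\gamma n}a_j^\theta .
\end{equation}
We have $a_0\le\rho$, $b_0=0$ and $\theta\alpha\ge20\gamma$. So as long as \eqref{e:rec} holds, \eqref{e:small} yields
\begin{equation}\label{e:close}
a_j\le a_j^\theta\le e^{-18\gamma n},\qquad b_j\le e^{-16\gamma n}.
\end{equation}

Suppose that $\Delta'_j$ and $y_j$ have been constructed, and write $m=m_j$. By \eqref{e:close} and Lemma \ref{linear}(3), the deficiency of $(y_j,T_{y_j}\Delta'_j)$ is at most $\delta_j+1$. Lemma \ref{step} then gives the disc $\Delta'_{j+1}$. Let $P'$ be its tangent plane at the center $f^my_j$. The vector $x_{j+1}-f^my_j$ has length at most $e^{Lm}a_j\le r_{j+1}/100$. By Lemma \ref{linear}(1) and Taylor's formula, its distance to $P'$ is at most
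\[
e^{\gamma m+\delta_j+1}a_j+e^{Lm}a_j^{1+\theta}\le(e^{\gamma m+\delta_j+1}+1)a_j.
\]
Let $y_{j+1}$ be the point of $\Delta'_{j+1}$ which has the same projection to $P'$ as $x_{j+1}$. It is within $2e^{Lm}a_j$ of the center, so
\[
|T_{y_{j+1}}\Delta'_{j+1}-P'|\le e^{\gamma n/2}(2e^{Lm}a_j)^\theta .
\]
The same bound holds at all points of the disc whose projection to $P'$ is closer to that of the center. By \eqref{e:close}, the distance from $y_{j+1}$ to $f^my_j+P'$ is therefore at most $a_j$. This gives the first inequality in \eqref{e:rec}. The second follows from the last display and Lemma \ref{linear}(2), which gives
\[
|P'-P_{j+1}|\le e^{2\delta_j+1}b_j+e^{4Lm}a_j^\theta.
\]

Let $V_x^v\subset\Delta+v$ be the pullback of $\frac18\Delta'_k$ along the chain $\Delta'_j$. For $j\ge1$, both $y_j$ and the center of $\Delta'_j$ are within $r_j/100$ of $x_j$, and $|y_0-x_0|\le r_0/100$. By Lemma \ref{step}(2) and backward induction, every $z\in V_x^v$ therefore satisfies $d_*(z,x)\le\frac14$. Hence the sets $V_x^v$, $x\in\mathcal N$, are disjoint, and $f^n$ maps them into $Y=(f^nX)^{r_k/4}$. By Lemmas \ref{step}(1) and \ref{linear}(3), the Jacobian of $f^n$ on $V_x^v$ agrees with that on $V_x$ up to a factor $C^k$. So $\vol V_x^v\ge C^{-k}\vol V_x$.

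Integrating over $v$ and using $f^n=f^n\circ\pi$, we obtain
\begin{align*}
C^{-k}\rho^{D-u}\sum_x\vol V_x&\le \mathrm{Leb}\{z\in\mathbb R^D:\dist(z,\Delta)\le\rho,\ f^nz\in Y\}\\
&\le C\rho^{D-d}\mu(\Delta^{2\rho}\cap f^{-n}Y).
\end{align*}
Choose $\psi$ between the indicator functions of $\Delta^{2\rho}$ and $\Delta^{3\rho}$, and $\varphi$ between those of $Y$ and $(f^nX)^{r_k}$, both with Lipschitz norm at most $C/\rho$. Then \eqref{e:mix} gives
\[
\mu(\Delta^{2\rho}\cap f^{-n}Y)\le Cr_0^u\rho^{d-u}\mu\big((f^nX)^{r_k}\big)+C\rho^{-2}e^{-\eta n}.
\]
Finally $\rho^{-2}e^{-\eta n}=\rho^de^{-\eta n/2}\le r_0^u\rho^{d-u}e^{-\eta n/2}$. This proves (3).
\end{proof}

\section{Proof of Theorem \ref{main1}}
Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of $\mu$, and let $u$ be the number of those which exceed $\gamma$. All discs in this section have dimension $u$. Put
\[
\Gamma=\min_i|\lambda_i-\gamma|,\qquad \epsilon=\min\Big\{\frac{\theta\gamma}{24},\frac\Gamma4\Big\},\qquad \epsilon'=\frac\epsilon{4d}.
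\]
Fix an integer $k$ with $\gamma(k-1)\ge C_1$. Let $m$ be large, and put $r=e^{-C_1m}$ and $n=km$. In this section $C$ may depend on $k$, but not on $m$.

We use the constant schemes $m_j=m$, $\delta_j=2\epsilon m$, $r_j=r$. Those with at least $k-1$ blocks satisfy the hypothesis of Proposition \ref{cover}(3).

Call $z\in M$ \emph{typical} if the following two conditions hold.
\begin{itemize}
\item For each $i\le d$, the logarithms of the $i$th singular values of $D_zf^m$, $D_{f^mz}f^m$ and $D_zf^{2m}$ are within $\epsilon'm$ of $\lambda_im$, $\lambda_im$ and $2\lambda_im$ respectively.
\item $\dist(f^iz,Z)\ge2e^{-m}$ for $0\le i<2m$.
\end{itemize}
Let $B_m$ be the set of points which are not typical.

\begin{lemma}\label{typical}
\begin{enumerate}
\item $\mu(B_m^r)\to0$ as $m\to\infty$.
\item $u\ge1$.
\item Let $m$ be large and $z$ typical. If $P\subset T_zM$ has dimension $u$ and $\delta_m(z,P)\le2\epsilon m$, then $\delta_m(f^mz,Df^mP)\le\epsilon m$.
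\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $r^\theta\le e^{-12Lm}$. So a point of $B_m^r$ violates one of the two conditions with $\epsilon'/2$ and $3e^{-m}$ in place of $\epsilon'$ and $2e^{-m}$. The first possibility has measure tending to zero by Oseledets' theorem. The second has measure at most $2m\,\mu(Z^{3e^{-m}})$, which tends to zero by the assumption on $Z$.

(2) Suppose that $u=0$. Then $\Phi_m=0$ at typical points. Choose $x$ such that $f^{jm}x$ is typical for all $j<k$. Proposition \ref{cover}(3), applied to $\Delta=X=\{x\}$, gives $1\le C(r^d+e^{-\eta n/2})$. This is false for large $m$.

(3) Let $\mathsf A$ and $\mathsf B$ be the $u$th exterior powers of $D_zf^m$ and $D_{f^mz}f^m$, restricted to the tangent spaces of $M$. Let $\omega$ be a unit $u$-vector representing $P$. By \eqref{e:Phi}, the two deficiencies equal
\[
\log\frac{\|\mathsf A\|}{|\mathsf A\omega|}\qquad\text{and}\qquad\log\frac{\|\mathsf B\|\,|\mathsf A\omega|}{|\mathsf B\mathsf A\omega|}.
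\]
Since $z$ is typical, $\|\mathsf B\mathsf A\|\ge e^{-3\epsilon m/4}\|\mathsf A\|\|\mathsf B\|$, and the second singular value of $\mathsf A$, if there is one, is at most $e^{-\Gamma m}\|\mathsf A\|$.

So there is a unit vector $e$ such that the image under $\mathsf A$ of any unit vector has the form $te+\xi$, with $|t|\le\|\mathsf A\|$ and $|\xi|\le e^{-\Gamma m}\|\mathsf A\|$. The bound on $\|\mathsf B\mathsf A\|$ then forces $|\mathsf Be|\ge\frac12e^{-3\epsilon m/4}\|\mathsf B\|$. For our $\omega$ we have $|\mathsf A\omega|\ge e^{-2\epsilon m}\|\mathsf A\|$, so $|\xi|\le e^{-2\epsilon m}|\mathsf A\omega|$ and $|t|\ge\frac12|\mathsf A\omega|$. Hence
\[
|\mathsf B\mathsf A\omega|\ge\big(\tfrac14e^{-3\epsilon m/4}-e^{-2\epsilon m}\big)\|\mathsf B\|\,|\mathsf A\omega|\ge e^{-\epsilon m}\|\mathsf B\|\,|\mathsf A\omega|.\qedhere
\]
\end{proof}

Let $x$ be a point of a disc in $M$. We call its block $j$ \emph{admissible} if the deficiency in this block is at most $2\epsilon m$. We call it \emph{safe} if the deficiency is at most $\epsilon m$ and $\dist(f^ix,Z)\ge2e^{-m}$ for $jm\le i<(j+1)m$. By Lemma \ref{typical}(3),
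\begin{equation}\label{e:upgrade}
\text{if block $j$ is admissible and $f^{jm}x$ is typical, then block $j+1$ is safe.}
\end{equation}

For a disc $\Delta\subset M$ of size $r$, let $X(\Delta)$ be the set of points of $\frac14\Delta$ whose blocks $0,\dots,k-1$ are safe. The disc is \emph{good} if $\vol X(\Delta)\ge\frac12\vol(\frac14\Delta)$. Apply Proposition \ref{cover} to $X(\Delta)$ and the scheme with $k$ blocks. We call the resulting discs $\Delta_x$ the \emph{children} of $\Delta$. Note that $V_x\subset\frac12\Delta$.

\begin{lemma}\label{children}
If $m$ is large and $\Delta$ is good, then the sum of $\vol V_x$ over the good children $\Delta_x$ is at least $r^u/C$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of points of $\frac12\Delta$ whose blocks $0,\dots,k-1$ are admissible, but whose blocks $k,\dots,2k-1$ are not all safe. For $y\in Y$, let $j+1\ge k$ be the first of the latter blocks which is not safe. Then blocks $0,\dots,j$ are admissible, and $f^{jm}y\in B_m$ by \eqref{e:upgrade}. For each $j$ we apply Proposition \ref{cover}(2),(3) with $j$ blocks. This gives
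\[
\vol Y\le Cr^u\big(\mu(B_m^r)+e^{-\eta(k-1)m/2}\big)=o(r^u).
\]
By Proposition \ref{cover}(1), blocks $0,\dots,k-1$ of every point of $V_x$ are admissible. So if $\Delta_x$ is not good, then $\vol(V_x\cap Y)\ge\vol V_x/C$. Since the multiplicity is bounded, these children contribute $o(r^u)$ to the sum. The sum over all children is at least $\vol X(\Delta)\ge r^u/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $K_m$ be the set of points whose forward orbit stays at distance at least $e^{-m}$ from $Z$. We first show that
\begin{equation}\label{e:slice}
\dim_H(K_m\cap\Delta)\ge u-C/m\qquad\text{for every good disc }\Delta.
\end{equation}
Consider the tree formed by $\Delta$, its good children, their good children, and so on. A node $\Delta'$ of generation $l$ determines a compact set $W\subset\Delta$, the pullback of $\frac12\Delta'$ along its ancestors. These sets are nested along branches. By Proposition \ref{cover}, those of generation $l$ have diameter at most $s_l=2re^{-\gamma nl/2}$ and overlap with multiplicity at most $C^l$. So each infinite branch determines a point of $\Delta$. At all times its orbit is within $e^{Lm}r\le e^{-m}$ of an orbit segment made of safe blocks, so the point lies in $K_m$.

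Give the root mass $1$, and divide the mass of each node among its good children in proportion to $\vol V_x$. This defines a probability measure $\nu$ on $K_m\cap\Delta$. By Lemma \ref{children} and the bound on Jacobians, a node of generation $l$ has mass at most $C^lr^{-u}\vol W$. If $s_{l+1}<s\le s_l$, every set $W$ of generation $l$ which meets a ball $B$ of radius $s$ lies in the concentric ball of radius $2s_l$. Hence
\[
\nu(B)\le C^{l+1}r^{-u}s_l^u\le C(m)\,C^ls^u.
\]
Since $l\le2\log(1/s)/(\gamma n)$, the mass distribution principle gives \eqref{e:slice}.

It remains to find many good discs in $U$. Let $H$ be the set of $z$ such that $f^{jm}z$ is typical for all $j<k$. Then $\mu(H)\to1$ as $m\to\infty$. Fix a nonempty open set $U'$ with closure in $U$. By averaging, there is $z_0\in U'\cap H$ with
\[
\mu(B(z_0,2r)\setminus H)=o(r^d).
\]
As $z_0$ is typical, there is a $u$-dimensional plane $P\subset T_{z_0}M$ with $\delta_m(z_0,P)=0$.

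Near $z_0$, write $M$ as a graph over $T_{z_0}M$, and lift to $M$ the affine planes $v+P$, where $v\in T_{z_0}M\cap P^\perp$ and $|v|\le r/2$. Each lift contains a disc $\Delta(v)\subset U$ of size $r$ centered over $v$. By Lemma \ref{linear}(3), all points of these discs have deficiency at most $1$ in block $0$. So by \eqref{e:upgrade}, the points of $H$ on them have safe blocks $0,\dots,k-1$. By Fubini's theorem, $\Delta(v)$ is good for a set of $v$ of positive $(d-u)$-dimensional measure.

We now use Marstrand's slicing theorem (cf. \cite[Lemma 1.4]{KM}). It states that if the slices of a Borel set $F\subset\mathbb R^{d-u}\times\mathbb R^u$ over a subset of $\mathbb R^{d-u}$ of positive measure have Hausdorff dimension at least $t$, then $\dim_HF\ge d-u+t$. With \eqref{e:slice} it gives $\dim_H(K_m\cap U)\ge d-C/m$. Choosing $m$ with $e^{-m-1}<c\le e^{-m}$ finishes the proof.
\end{proof}

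\section{Proof of Theorem \ref{main2}}
By uniform approximation and a change of sign, it is enough to bound $\mu\{S_n\varphi\ge\epsilon_1n\}$, where $\varphi$ is Lipschitz, $\int\varphi\,d\mu=0$ and $\epsilon_1>0$. Choose $0<\beta\le1$ with $\beta L<\epsilon_1$, and put
\[
\Psi_n=S_n\varphi+\beta\Phi_n\ \ge\ S_n\varphi .
\]
This sequence is subadditive, and $|\Psi_n|\le L_1n$ for some $L_1\ge1$. By Kingman's theorem, $\Psi_n/n$ converges almost everywhere to a constant $s_*\in[0,\beta L]$. Let
\[
s=\inf\Big\{t\in\mathbb R:\limsup_{n\to\infty}\frac1n\log\mu\{\Psi_n\ge tn\}<0\Big\}\le L_1 .
\]
Since $s_*<\epsilon_1$, it suffices to prove that $s\le s_*$. We assume that $s>s_*$ and put $s_1=(s+s_*)/2$.

Let
\[
C_2=C_1+18L,\qquad\kappa=\frac{\gamma}{13C_2}<\frac1{36}.
\]
We choose the remaining parameters in the following order: a small $\epsilon>0$, with $\epsilon'=\epsilon/(8L_1)$; a large $\Lambda$; a large integer $\tau\ge m_*$; and finally a large multiple $N$ of $\tau$. We will show that
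\begin{equation}\label{e:goal}
\mu\{\Psi_N\ge(s-\epsilon)N\}\ \text{ decays exponentially as }N\to\infty\text{ in }\tau\mathbb N.
\end{equation}
By subadditivity, $\mu\{\Psi_n\ge(s-\epsilon/2)n\}$ then decays exponentially along all integers. This contradicts the definition of $s$.

\subsection{Rare events}
Put
\[
A_\tau=\{\Psi_\tau>s_1\tau\},\qquad A_m=\{\Psi_m>(s+\epsilon)m\}\quad\text{for }m=2\tau,3\tau,\dots
\]
By Lemma \ref{linear}(3), $\Psi_m$ varies by a bounded amount over distances $e^{-C_1m}$. If $\tau$ is large enough, we therefore have
\begin{equation}\label{e:rare}
\mu\big(A_m^{\exp(-C_1m)}\big)+e^{-\eta m/2}\le e^{-\Lambda m/\tau}\qquad\text{for all }m\in\tau\mathbb N.
\end{equation}
For $m=\tau$ this holds because $s_1>s_*$. For $m\ge2\tau$ it holds because $\mu\{\Psi_m\ge(s+\epsilon/2)m\}$ decays exponentially.

Fix $x$ with $\Psi_N(x)\ge(s-\epsilon)N$. An interval $I=[t,t+m]\subset[0,N]$ with endpoints in $\tau\mathbb Z$ and $m>0$ is \emph{marked} if $f^tx\in A_m$. By \eqref{e:rare}, the points which have a marked interval of length at least $\epsilon'N$ form a set of measure at most $N^2e^{-\Lambda\epsilon'N/\tau}$. So we may assume that all marked intervals of $x$ are shorter than $\epsilon'N$.

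\subsection{Blocks of varying length}
Define a $\kappa$-Lipschitz function on $\mathbb R$ by
\[
h(t)=\max\Big\{\tau,\ \max_{I\text{ marked}}\big(2|I|-\kappa\dist(t,I)\big)\Big\}.
\]
Put $t_0=0$ and $t_{j+1}=t_j+m_j$, where $m_j$ is $h(t_j)$ rounded up to a multiple of $\tau$. Thus $h(t_j)\le m_j\le2h(t_j)$, and consequently
\begin{equation}\label{e:length}
m_j\le3h(t)\qquad\text{for all }t\in[t_j,t_{j+1}].
\end{equation}
Let $N'=t_q$ be the last of these times which does not exceed $N$. Then $N-N'\le4\epsilon'N$. The \emph{blocks} are the intervals $[t_j,t_{j+1}]$ with $j<q$. No block is marked, since otherwise $h(t_j)\ge2m_j$.

Fix once and for all a finite cover of $M$ by compact subsets of coordinate charts. The wedge products of coordinate vectors form bases of the exterior powers. So in a chart at $x$ there is a coordinate plane $P\subset T_xM$, of some dimension $u\ge0$, with
\[
J_{N'}(x,P)\ge\Phi_{N'}(x)-C.
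\]
Let $\delta'_j$ be the deficiency of $(x,P)$ in block $j$. By the additivity of $J$ and the subadditivity of $\Psi$,
\begin{align*}
\sum_{j<q}\Psi_{m_j}(f^{t_j}x)&=S_{N'}\varphi(x)+\beta J_{N'}(x,P)+\beta\sum_{j<q}\delta'_j\\
&\ge\Big(s-\frac{3\epsilon}2\Big)N-C+\beta\sum_{j<q}\delta'_j .
\end{align*}
Let $T$ be the total length of the blocks of length $\tau$. Since no block is marked, the left side is at most $(s+\epsilon)N-(s-s_1)T$. Hence
\[
\beta\sum_{j<q}\delta'_j+(s-s_1)T\le3\epsilon N.
\]
Let $\delta_j$ be $\delta'_j$ rounded up to a multiple of $\epsilon\tau$. Then $\delta_j\le2Lm_j$, and for small $\epsilon$ we get
\begin{equation}\label{e:total}
\sum_{j<q}\delta_j\le\frac{4\epsilon N}\beta,\qquad N'-T\ge\frac N2 .
\end{equation}

We complete these data to a scheme. Redefine $m_q=\tau$, and put $r_j=e^{-R_j}$, where
\[
R_0=C_2m_0,\qquad R_{j+1}=\max\Big\{C_2m_{j+1},\ R_j-\frac{\gamma m_j}2+\frac{6\delta_j}\theta\Big\}.
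\]
Then \eqref{e:radii} holds for every block, and $(x,P)$ follows this scheme.

To bound $R_j$, let $Q\ge0$ be the right-continuous function which vanishes for $t<0$, jumps up by $6\delta_j/\theta$ at each $t_j$ with $j<q$, and otherwise decreases at rate $\gamma/4$ while it is positive. By \eqref{e:total},
\begin{equation}\label{e:queue}
\mathrm{Leb}\{t:Q(t)>0\}=\frac{24}{\theta\gamma}\sum_{j<q}\delta_j\le\frac{96\,\epsilon N}{\theta\gamma\beta}.
\end{equation}
For each $j$ there is $l\le j$ with
\[
R_j=C_2m_l-\frac\gamma2(t_j-t_l)+\frac6\theta\sum_{l\le i<j}\delta_i .
\]
Here $m_l\le2h(t_j)+2\kappa(t_j-t_l)$ and $2C_2\kappa\le\gamma/4$. Therefore
\begin{equation}\label{e:R}
R_j\le2C_2h(t_j)+Q(t_j).
\end{equation}

\subsection{Selection of marked intervals}
The next lemma finds many marked intervals, each preceded by a stretch of time to which Proposition \ref{cover}(3) applies.

\begin{lemma}\label{select}
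There is a family $\mathcal I$ of disjoint marked intervals with $\sum_{I\in\mathcal I}|I|\ge\kappa N/50$, and there are indices $a=a(I)<b=b(I)<q$ for $I\in\mathcal I$, such that the intervals $[t_a,t_b]$ are disjoint and
\begin{enumerate}
\item $t_b-t_a\ge|I|$, and $r_j\ge e^{-\gamma(t_b-t_a)}$ for $a\le j\le b$;
\item $0\le\min I-t_b\le18|I|$, and $r_b\le e^{-C_2|I|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a marked interval $I$, let $\hat I$ be its closed $3|I|/\kappa$-neighborhood in $\mathbb R$. Consider a block with $m_j>\tau$. Then $h(t_j)>\tau$, so
\[
h(t_j)=2|I|-\kappa\dist(t_j,I)
\]
for some marked $I$. We have $\dist(t_j,I)\le2|I|/\kappa$ and $m_j\le4|I|$, so the block lies in $\hat I$. At the point of $I$ nearest to $t_j$, the Lipschitz bound gives $h\le2|I|$. Hence
\begin{equation}\label{e:h}
h\le6|I|\quad\text{on }\hat I .
\end{equation}

By \eqref{e:total}, the intervals $\hat I$ obtained in this way cover a set of length at least $N/2$. By Vitali's lemma, some disjoint subfamily has total length at least $N/6$. As $|\hat I|\le7|I|/\kappa$, this subfamily satisfies $\sum|I|\ge\kappa N/42$.

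We discard the intervals with $\hat I\not\subset[0,N']$. There are at most two of them, and each $I$ is shorter than $\epsilon'N$. We also discard $I$ if $Q(t)>|I|$ for some $t\in\hat I$ with $t\le\min I$. In that case $Q>0$ on $[t,t+|I|]\subset\hat I$, so the total length of these $I$ is bounded by \eqref{e:queue}. For small $\epsilon$, the remaining family $\mathcal I$ has total length at least $\kappa N/50$.

For $I\in\mathcal I$, let $t_b$ be the last block endpoint not exceeding $\min I$, and let $t_a$ be the first one not less than $\min I-2|I|/\kappa$. Then $[t_a,t_b]\subset\hat I$. By \eqref{e:length} and \eqref{e:h}, every block which meets $\hat I$ has length at most $18|I|$. Hence $\min I-t_b\le18|I|$ and
\[
t_b-t_a\ge2|I|/\kappa-36|I|\ge|I|/\kappa.
\]
For $a\le j\le b$, \eqref{e:R} and \eqref{e:h} give
\[
R_j\le13C_2|I|=\gamma|I|/\kappa\le\gamma(t_b-t_a).
\]
Finally $R_b\ge C_2h(t_b)\ge C_2(2-18\kappa)|I|\ge C_2|I|$.
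\end{proof}

\subsection{The measure estimate}
\begin{proof}[Proof of Theorem \ref{main2}]
We have associated to $x$ a \emph{type}. It consists of the chart, the coordinate plane, the times $t_j$, the numbers $\delta_j$, and the family $\mathcal I$. The type determines the radii $r_j$ and the indices $a(I),b(I)$. All times are multiples of $\tau$ in $[0,N]$. By \eqref{e:total}, the numbers $\delta_j/(\epsilon\tau)$ are at most $N/\tau$ nonnegative integers with sum at most $4N/(\beta\tau)$. So there are at most $C_3^{N/\tau}$ types, where $C_3$ does not depend on $\Lambda$ or $\tau$.

Fix a type. For $0\le j\le q$, let $\mathcal X_j$ be the set of pairs $(z,P)$, with $P\subset T_zM$ of dimension $u$, such that
\begin{itemize}
\item $(z,P)$ follows the part of the scheme formed by blocks $j,\dots,q-1$;
\item $f^{\min I-t_j}z\in A_{|I|}$ for every $I\in\mathcal I$ with $a(I)\ge j$.
\end{itemize}
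Put
\[
\mathsf M_j=\sup_\Delta\ r_j^{-u}\vol\{z\in\tfrac12\Delta:(z,T_z\Delta)\in\mathcal X_j\},
\]
where the supremum is over all $u$-dimensional discs $\Delta\subset M$ of size $r_j$. Clearly $\mathsf M_q\le C$.

Let $a<b$. Apply Proposition \ref{cover}, with blocks $a,\dots,b-1$, to the set $X$ which appears in the definition of $\mathsf M_a$. The image of $X\cap V_z$ under $f^{t_b-t_a}$ consists of points of $\frac12\Delta_z$ which, with their tangent planes, belong to $\mathcal X_b$. By the bound on Jacobians,
\begin{equation}\label{e:transfer}
\vol X\le C^{b-a}\,\mathsf M_b\sum_{z\in\mathcal N}\vol V_z .
\end{equation}
With Proposition \ref{cover}(2), this shows that $\mathsf M_j\le C\mathsf M_{j+1}$ for every $j<q$.

Now let $a=a(I)$ and $b=b(I)$ with $I\in\mathcal I$, and put $w=\min I-t_b$. Then $f^{t_b-t_a}X\subset f^{-w}A_{|I|}$. By Lemma \ref{select}(2), $r_be^{Lw}\le e^{-C_1|I|}$. Hence
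\[
(f^{t_b-t_a}X)^{r_b}\subset f^{-w}\big(A_{|I|}^{\exp(-C_1|I|)}\big).
\]
By Lemma \ref{select}(1), Proposition \ref{cover}(3) applies. Combining it with \eqref{e:rare}, \eqref{e:transfer} and the invariance of $\mu$, we get
\[
\mathsf M_a\le C^{b-a}e^{-\Lambda|I|/\tau}\,\mathsf M_b .
\]
We multiply these estimates along $[0,N']$. Since $q\le N/\tau$, the result is
\[
\mathsf M_0\le C^{N/\tau}\exp\Big(-\frac{\Lambda\kappa N}{50\,\tau}\Big).
\]

The chart of our type is foliated by leaves parallel to the chosen coordinate plane. These leaves have uniformly bounded curvature, and $r_0\le e^{-C_2\tau}$ is small. So the part of each leaf in the chosen compact set is covered by at most $Cr_0^{-u}$ sets $\frac12\Delta$, where $\Delta$ is a disc of size $r_0$ inside the leaf. Every point of our type, with the tangent plane of its leaf, lies in the Borel set $\mathcal X_0$. By Fubini's theorem, the points of this type lie in a set of measure at most $C\mathsf M_0$. Summing over the types,
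\[
\mu\{\Psi_N\ge(s-\epsilon)N\}\le N^2e^{-\Lambda\epsilon'N/\tau}+\Big(CC_3\,e^{-\Lambda\kappa/50}\Big)^{N/\tau}.
\]
The constants $C$ and $C_3$ do not depend on $\Lambda$ or $\tau$. So we may choose $\Lambda$ such that $CC_3e^{-\Lambda\kappa/50}<1$. This proves \eqref{e:goal}, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{main3}}
\begin{proof}[Proof of Theorem \ref{main3}]
For a continuous $\varphi$ and $\epsilon>0$, let $D_n(\epsilon)$ be the set in Theorem \ref{main2}. Put $s_n=e^{-(L+1)n}$. Two points within distance $s_n$ stay within distance $e^{-n}$ for $n$ iterates. By uniform continuity, the $s_n$-neighborhood of $D_n(\epsilon/2)$ lies in $D_n(\epsilon/4)$ for large $n$. So by Theorem \ref{main2} its measure is at most $Ce^{-cn}$, where we may take $c\le1$. Hence $D_n(\epsilon/2)$ is covered by at most
\[
Ce^{-cn}s_n^{-d}=Cs_n^{-d'}\qquad\text{balls of radius }s_n,\qquad\text{where }d'=d-\frac c{L+1}.
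\]

The set in (2) is contained in $\bigcup_{n\ge n_0}D_n(\epsilon/2)$ for every $n_0$. Since $\sum_ns_n^{t-d'}<\infty$ for all $t>d'$, its Hausdorff dimension is at most $d'$.

For (1), take a nonzero continuous $\varphi\ge0$ supported in $O$, and let $\epsilon=\int\varphi\,d\mu$. The set in (1) lies in $D_n(\epsilon/2)$ for every $n$. As $s_{n+1}/s_n$ is constant, its upper box dimension is at most $d'$.
\end{proof}

Theorems \ref{main1} and \ref{main3} together show that the dimension of the set of orbits missing a ball is never full, but tends to $d$ as the ball shrinks:

\begin{corollary}
Let $f$ be exponentially mixing and $y\in M$. There is $C>0$ such that for all small $c>0$,
\[
d-\frac C{|\log c|}\le\dim_H\{x\in M:\dist(f^k(x),y)\ge c\text{ for all }k\ge0\}<d.
\]
\end{corollary}

The proof of Theorem \ref{main2} is by contradiction, and it gives no explicit value for the exponential rate or for the dimension drop. The discs used in Section 3 depend on $f$. So our argument does not show that $E(f,\{y\})$ is winning for Schmidt games, and it does not address the question at the end of \cite{Wu} on the intersection of such sets for several maps.

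\end{document}
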